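\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{quest}[theo]{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exem}[theo]{Example}
\newtheorem{rem}[theo]{Remark}

\newcommand{\DB}{\mathrm{D^b}}
\newcommand{\DP}{\mathrm{D^{perf}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathbf{R}\mathcal{H}om}
\newcommand{\ot}{\otimes}

\title{\sc Root stacks and categorical crepant resolutions of singularities}
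\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be any complex variety with Gorenstein rational singularities. We construct a categorical weakly crepant resolution of $X$ inside the derived category of a root stack over a resolution of $X$. The orders of the roots are read off from the discrepancies. We also show that no root is needed when $X$ can be resolved by divisorial contractions with smooth centres. This extends Abuaf's theorem on wonderful resolutions, and it gives every threefold with Gorenstein rational singularities a categorical weakly crepant resolution inside an ordinary resolution.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a complex variety with Gorenstein rational singularities. A resolution $\pi:\tilde X\to X$ is crepant exactly when the left and right adjoints of the derived direct image agree on perfect complexes. Such resolutions seldom exist, and Kuznetsov \cite{Kuz} proposed to impose this condition on a part of $\DB(\tilde X)$ only. We use the following form of his definition, in which all functors are derived.

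\begin{defi}\label{def}
Let $\pi:\Y\to X$ be a proper morphism from a smooth variety or a smooth Deligne--Mumford stack to a variety, with $\pi_*\OO_\Y=\OO_X$. A \textbf{categorical weakly crepant resolution of $X$ inside $\Y$} is an admissible subcategory $\T\subset\DB(\Y)$ which contains $\pi^*\DP(X)$, and for which there are functorial isomorphisms
\[
\Hom(\pi_*T,F)\simeq\Hom(T,\pi^*F),\qquad T\in\T,\quad F\in\DP(X).
\]
It is \textbf{$X$-linear} if it is stable under tensor product with $\pi^*\DP(X)$.
\end{defi}

When $\Y$ is a resolution of singularities of $X$, this is the notion studied by Abuaf in \cite{Abu12}. Kuznetsov obtained such categories from Lefschetz decompositions of an irreducible exceptional divisor. Abuaf went on to treat \emph{wonderful resolutions}. These are sequences of blow-ups along smooth normally flat centres, with Gorenstein intermediate varieties, in which the later centres meet the earlier exceptional divisors properly and resolve them wonderfully in turn. His main result is the following.

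\begin{theo}[\cite{Abu12}]\label{abuaf}
A variety with Gorenstein rational singularities which has a wonderful resolution has a categorical weakly crepant resolution inside it.
\end{theo}

Further cases have been settled since then: varieties related to the Tits--Freudenthal magic square \cite{Abu13}, certain cyclic quotients \cite{KPS}, nodes \cite{Cat,KS} and isolated $A_2$ singularities \cite{Fie}. With other ambient categories, one can also treat many quotient singularities \cite{Abu14,SVdB}, toric Landau--Ginzburg models \cite{FK} and normal crossing varieties \cite{SNC}. The general construction of Kuznetsov and Lunts \cite{KL} does not address crepancy.

The introduction of \cite{Abu12} raises the hope that Theorem \ref{abuaf} holds without any hypothesis on the resolution. We prove that it does, provided one may extract roots of the exceptional divisors.

\begin{theo}[Main Theorem]\label{intromain}
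Every variety $X$ with Gorenstein rational singularities has an $X$-linear categorical weakly crepant resolution inside a root stack $\Y$ over a resolution of $X$. The morphism $\Y\to X$ is an isomorphism over the smooth locus of $X$.
\end{theo}

The variety $X$ need not be quasi-projective, and its singularities need not be isolated. The hypothesis on the singularities is also necessary (Remark \ref{converse}). The stack can be traded for a smooth variety of larger dimension, which gives a categorical resolution in Kuznetsov's original sense.

\begin{cor}\label{stable}
Every variety $X$ with Gorenstein rational singularities has an $X$-linear categorical weakly crepant resolution inside a smooth variety $W$, which is projective over $X$ and birational over $X$ to $X\times\PP^N$ for some $N$.
\end{cor}

The construction is explicit. On a suitable log resolution $\nu:Y\to X$ with reduced exceptional divisor $E=\sum E_j$, write
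\[
A=K_Y+E-\nu^*K_X=\sum a_jE_j .
\]
Let $m$ be a common multiple of the $a_j$, and take a root of order $m/a_j$ along $E_j$. On the resulting stack all the discrepancies are equal to $m-1$. Kuznetsov's construction can then be imitated with a reducible divisor, if one has a substitute for Kodaira vanishing. The divisor $-A$ is not relatively nef in general. Nevertheless, the minimal model program yields
\[
\nu_*\OO_Y(\lfloor tA\rfloor)=\OO_X\qquad\text{for all rational }0<t<1 .
\]
A relative form of this statement (Theorem \ref{vanishing}) takes care of non-isolated singularities.

Our second result stays within the definition of \cite{Abu12}. Roughly speaking, a \emph{divisorial resolution} is a composition of divisorial contractions with smooth centres between canonical varieties (Definition \ref{divisorial}). No flatness or transversality is required, and the intermediate varieties need not be Gorenstein. Wonderful resolutions are a special case.

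\begin{theo}\label{introdiv}
A variety $X$ with Gorenstein rational singularities which has a divisorial resolution has an $X$-linear categorical weakly crepant resolution inside it.
\end{theo}

Combined with a theorem of J.~A.~Chen \cite{Che}, this confirms Abuaf's hope in dimension three, in its original form.

\begin{cor}\label{threefolds}
Every variety of dimension at most $3$ with Gorenstein rational singularities has a categorical weakly crepant resolution inside an ordinary resolution of singularities.
\end{cor}

We do not know whether the roots can always be avoided in dimension $4$ and higher.

Section 2 introduces the two kinds of resolutions that we use. Section 3 contains the proofs of the two theorems, which rest on a common criterion. In Section 4 we prove Corollary \ref{stable} and discuss the remaining question.

\section{Prepared resolutions and divisorial resolutions}

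A \textbf{variety} is an integral separated scheme of finite type over $\CC$. The functors $f_*$, $f^*$ and $\ot$ are derived, and $\R^if_*$ denotes the $i$-th cohomology sheaf of $f_*$. Thus an equality $f_*\OO(D)=\OO(D')$ includes the vanishing of the higher direct images. For singularities and the minimal model program we follow \cite{KM}. A Gorenstein variety has rational singularities if and only if it has canonical singularities \cite[Corollary 5.24]{KM}.

\subsection{Prepared resolutions}

Let $X$ be a normal variety. By a \textbf{log resolution} we mean a projective resolution $\nu:Y\to X$ which is an isomorphism over the smooth locus, and such that $E=\nu^{-1}(X_{\rm sing})_{\rm red}$ is a simple normal crossing divisor $\sum E_j$.

The subvarieties $\nu(E_j)$ are the \textbf{centres} of $\nu$. For a centre $Z$, let $E_Z$ be the sum of the $E_j$ whose image is exactly $Z$. A \textbf{stratum} of $E_Z$ is an irreducible component of an intersection of components of $E_Z$. Resolutions arranged along similar lines appear in \cite{AH}.

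\begin{defi}
A log resolution is \textbf{prepared} if every centre $Z$ has the following properties.
\begin{itemize}
\item[(P1)] The sets $\nu^{-1}(Z)$ and $E_Z$ agree over a neighbourhood of the generic point of $Z$.
\item[(P2)] Every stratum of $E_Z$ maps onto $Z$.
\item[(P3)] The morphism $\nu$ factors as $Y\xrightarrow{g_Z}V_Z\to X$, where $V_Z\to X$ is a projective birational morphism of varieties and an isomorphism over $X\setminus Z_{\rm sing}$, and the strict transform $\tilde Z\subset V_Z$ of $Z$ is smooth.
\end{itemize}
\end{defi}

\begin{exem}
If the singularities of $X$ are isolated, every log resolution is prepared, with $V_Z=X$.
\end{exem}

\begin{prop}\label{prepared}
Every normal variety has a prepared resolution.
\end{prop}

\begin{proof}
Start from any log resolution. Let $Y'\to Y$ be the blow-up of a smooth subvariety $C\subset E$ having normal crossings with $E$, and let $Z$ be a centre with $\dim Z>\dim\nu(C)$. Then $Y'$ is a log resolution and $E'_Z$ is the strict transform of $E_Z$. Since $E'$ has normal crossings, no stratum of $E'_Z$ lies in the new exceptional divisor. So the strata of $E'_Z$ are the strict transforms of the strata of $E_Z$ not contained in $C$. In particular, such a blow-up preserves each of (P1), (P2) and (P3) for $Z$.

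We argue by descending induction on $d$. Assume that the centres of dimension $>d$ have the three properties, and let $Z_1,\dots,Z_k$ be the centres of dimension $d$. By resolution of singularities applied to $Z_i$, there is an ideal $\mathfrak b_i\subset\OO_X$, with cosupport in $(Z_i)_{\rm sing}$, whose blow-up makes the strict transform of $Z_i$ smooth.

Principalize on $Y$ the product of the ideals $I_{Z_i}\mathfrak b_i$, by blow-ups as above lying over $\bigcup Z_i$ (\cite{Hir}, \cite[Chapter 3]{Kol}). Each new divisor has as centre either some $Z_i$ or a variety of dimension $<d$. Now each $\nu^{-1}(Z_i)$ is a divisor and each $\mathfrak b_i\OO_Y$ is invertible. This gives (P1) and (P3) for the $Z_i$.

If a stratum of some $E_{Z_i}$ does not map onto $Z_i$, blow it up. Its image has dimension $<d$. By the first paragraph, the total number of such strata drops and the properties already obtained are preserved. After finitely many steps (P2) holds for all the $Z_i$.
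\end{proof}

\subsection{Prepared resolutions and cohomology of the exceptional divisors}

Let $Z$ be a centre of a prepared resolution. The morphism $g_Z$ restricts to a surjection $q:E_Z\to\tilde Z$. It need not be flat, and the next proposition takes the place of normal flatness.

\begin{prop}\label{acyclic}
If $X$ has rational singularities, then the natural map $u:\OO_{\tilde Z}\to q_*\OO_{E_Z}$ is an isomorphism.
\end{prop}

\begin{proof}
We first work over a dense open subset $Z^\circ$ of the smooth locus of $Z$, where the argument is classical (compare \cite[Lemma 1.2]{Nam}). By (P1) and generic smoothness, we may assume that $q$ is flat over $Z^\circ$, and that its fibre over $z\in Z^\circ$ is the projective simple normal crossing scheme $F=\nu^{-1}(z)_{\rm red}$. This fibre is connected. By Hodge theory, $H^i(F,\CC)\to H^i(F,\OO_F)$ is surjective. This map factors as
\[
H^i(F,\CC)=(\R^i\nu_*\CC)_z\to(\R^i\nu_*\OO_Y^{\rm an})_z\to H^i(F,\OO_F),
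\]
and the middle term vanishes for $i>0$. So $u$ is an isomorphism over $Z^\circ$.

Next, all the sheaves $\R^iq_*\omega_{E_Z}$ are torsion free on $\tilde Z$. This is clear for $i=0$. For $i>0$, Grauert--Riemenschneider vanishing identifies them with $\R^ig_{Z*}\omega_Y(E_Z)$. By the torsion-freeness theorem \cite[Theorem 6.3(i)]{Fuj}, the support of a non-zero local section of this sheaf contains the image of $Y$ or of a stratum of $E_Z$. The assertion follows from (P2).

Put $e=\dim E_Z-\dim Z$. By Grothendieck duality, applying $\RHom(-,\omega_{\tilde Z})$ to $u$ gives a map
\[
u^\vee:q_*\omega_{E_Z}[e]\to\omega_{\tilde Z}.
\]
It is generically an isomorphism. By torsion-freeness, its source is a sheaf and it is injective.

Finally, $u$ has a left inverse. Indeed, choose a subvariety of $E_Z$ which is generically finite and surjective over $\tilde Z$, and resolve it to get $h:Z'\to\tilde Z$. The composition
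\[
\OO_{\tilde Z}\xrightarrow{u}q_*\OO_{E_Z}\to h_*\OO_{Z'}\to h_*\omega_{Z'/\tilde Z}\to\OO_{\tilde Z}
\]
is multiplication by $\deg h$. So $u^\vee$ is also surjective, and $u$ is an isomorphism.
\end{proof}

\subsection{Divisorial resolutions}

\begin{defi}\label{divisorial}
A \textbf{divisorial resolution} of $X$ is a sequence of projective birational morphisms of varieties with canonical singularities
\[
X_s\xrightarrow{f_s}X_{s-1}\to\cdots\xrightarrow{f_1}X_0\to X,
\]
where $X_s$ is smooth, $X_0\to X$ is crepant, and for $1\le i\le s$:
\begin{enumerate}
\item $f_i$ has exactly one exceptional prime divisor $F_i$,
\item $-F_i$ is $\QQ$-Cartier and $f_i$-nef,
\item the subvariety $f_i(F_i)\subset X_{i-1}$ is smooth.
\end{enumerate}
\end{defi}

\begin{exem}[Wonderful resolutions]
In a wonderful resolution of a variety with Gorenstein rational singularities, the intermediate varieties are canonical and the exceptional Cartier divisors are irreducible \cite[Propositions 2.2.1 and 2.2.2]{Abu12}. Such a resolution is therefore divisorial.
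\end{exem}

\begin{exem}[Threefolds]\label{chen}
Let $X$ be a threefold with Gorenstein rational singularities. There is a projective crepant morphism $X_0\to X$ with $X_0$ terminal \cite[Corollary 1.4.3]{BCHM}, and $X_0$ has finitely many singular points.

The main theorem of \cite{Che} states that every germ of terminal threefold singularity is resolved by a finite sequence of weighted blow-ups, each of which is a divisorial contraction to a point between terminal threefolds. Each step has a prime exceptional divisor, which is $\QQ$-Cartier and relatively anti-ample. Each step is also the blow-up of an ideal of finite colength, so it can be performed on the algebraic variety itself. Hence $X$ has a divisorial resolution.

In dimension $2$ the minimal resolution is crepant. Corollary \ref{threefolds} thus follows from Theorem \ref{introdiv}.
\end{exem}

\begin{exem}[Simple singularities]
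Consider an ADE singularity $z_1^2+\dots+z_{n-1}^2+g(x,y)=0$ of dimension $n\ge4$. The exceptional divisor of its blow-up is a quadric of rank at least $3$, hence prime. The new singular points have equations of the same form, with the same functions of two variables as for the Du Val surface $z^2+g(x,y)=0$. So repeatedly blowing up singular points gives a divisorial resolution. It is wonderful only in type $A_1$.
\end{exem}

\section{Categorical crepant resolutions and root stacks}

\subsection{Categorical crepant resolutions inside a root stack}\label{roots}

Let $X$ have Gorenstein rational singularities, and let $\nu:Y\to X$ be a log resolution. The coefficients of
\[
A=K_Y+E-\nu^*K_X=\sum a_jE_j
\]
are positive integers. Let $m$ be a positive common multiple of them, and put $r_j=m/a_j$.

Let $\rho:\Y\to Y$ be the stack obtained by taking a root of order $r_j$ along each $E_j$ (see \cite{Cad,MO}), and put $\pi=\nu\rho$. It is a smooth Deligne--Mumford stack with a simple normal crossing divisor $\E=\sum\E_j$ such that $\rho^*E_j=r_j\E_j$. The functor $\rho_*$ is exact on sheaves, its right adjoint is $\rho^*(-)\ot\omega_{\Y/Y}$, and
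\begin{equation}\label{floor}
\rho_*\OO_\Y\Big(\sum d_j\E_j\Big)=\OO_Y\Big(\sum\lfloor d_j/r_j\rfloor E_j\Big).
\end{equation}
Since $K_\Y+\E=\rho^*(K_Y+E)$, our choice of orders gives
\begin{equation}\label{canonical}
K_{\Y/X}=\rho^*A-\E=(m-1)\E .
\end{equation}
Together with Proposition \ref{prepared}, the following statement implies Theorem \ref{intromain}.

\begin{theo}\label{main}
Assume that $\nu$ is prepared, with $N$ centres. Then there is a semi-orthogonal decomposition
\[
\DB(\Y)=\langle\A_{(m-1)N},\dots,\A_1,\T\rangle,
\]
in which the $\A_\alpha$ consist of $m-1$ copies of $\DB(\tilde Z)$ for each centre $Z$, and $\T$ is an $X$-linear categorical weakly crepant resolution of $X$.
\end{theo}

For instance, if $X$ has a single singular point, any log resolution may be used, and the decomposition is
\[
\DB(\Y)=\langle\OO_\E((m-1)\E),\dots,\OO_\E(\E),\T\rangle .
\]

\begin{rem}\label{converse}
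Conversely, suppose that a variety $X$ has a categorical weakly crepant resolution $\T$ inside a root stack over a resolution. Its singularities are rational because $\pi_*\OO_\Y=\OO_X$. Every skyscraper sheaf $\CC_x$ is the direct image of an object of $\DB(\Y)$, hence of an object $T\in\T$, as $\pi_*$ kills $\T^\perp$. So $\mathrm{Ext}^i(\CC_x,\OO_X)=\mathrm{Ext}^i(T,\OO_\Y)$ vanishes for $i\gg0$, and $X$ is Gorenstein.
\end{rem}

\subsection{Lefschetz chains and semi-orthogonal decompositions}

In this subsection $X$ has Gorenstein rational singularities, and $\pi:\Y\to X$ is either a resolution or a root stack as above. Given divisors $G_1,\dots,G_n$, we write $G_{\alpha,\beta}=G_\alpha+\dots+G_\beta$.

\begin{defi}
A \textbf{Lefschetz chain} on $\Y$ is a sequence of effective Cartier divisors $G_1,\dots,G_n$ with sum $K_{\Y/X}$, together with $X$-morphisms $p_\alpha:\Y\to V_\alpha$ to varieties proper over $X$ and smooth closed subvarieties $S_\alpha\subset V_\alpha$, such that:
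\begin{itemize}
\item[(C1)] $p_\alpha$ restricts to a morphism $q_\alpha:G_\alpha\to S_\alpha$ with $q_{\alpha*}\OO_{G_\alpha}=\OO_{S_\alpha}$;
\item[(C2)] $p_{\beta*}\OO_{G_\beta}(G_{\alpha,\beta})=0$ for $\alpha\le\beta$;
\item[(C3)] $(p_\alpha,p_\beta)_*\big(\OO_{G_\alpha}\ot\OO_{G_\beta}(G_{\alpha,\beta})\big)=0$ on $V_\alpha\times V_\beta$ for $\alpha<\beta$.
\end{itemize}
\end{defi}

The next proposition isolates the formal part of the arguments of \cite[Section 4]{Kuz} and \cite[Section 3.2]{Abu12}. Let $i_\alpha:G_\alpha\to\Y$ be the inclusion.

\begin{prop}\label{criterion}
Given a Lefschetz chain, the functors
\[
\Phi_\alpha:\DB(S_\alpha)\to\DB(\Y),\qquad F\mapsto i_{\alpha*}q_\alpha^*F\ot\OO_\Y(G_{1,\alpha}),
\]
are fully faithful. Their images $\A_\alpha$ fit in a semi-orthogonal decomposition
\[
\DB(\Y)=\langle\A_n,\dots,\A_1,\T\rangle,
\]
and $\T$ is an $X$-linear categorical weakly crepant resolution of $X$.
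\end{prop}

\begin{proof}
\emph{Step 1: the $\Phi_\alpha$ are admissible embeddings.} As $S_\alpha$ is smooth, $q_\alpha^*F$ is perfect, so $\Phi_\alpha$ is well defined. Its right adjoint is $\Phi_\alpha^!=q_{\alpha*}i_\alpha^!(-\ot\OO(-G_{1,\alpha}))$. It also has a left adjoint, because
\[
\Phi_\alpha(F)^\vee\simeq\Phi_\alpha(F^\vee)\ot\OO(G_\alpha-2G_{1,\alpha})[-1].
\]
For $H$ perfect on the Cartier divisor $G_\alpha$, there is an exact triangle $H\to i_\alpha^!i_{\alpha*}H\to H(G_\alpha)[-1]$. Taking $H=q_\alpha^*F$, we get a triangle
\[
F\ot q_{\alpha*}\OO_{G_\alpha}\to\Phi_\alpha^!\Phi_\alpha F\to F\ot q_{\alpha*}\OO_{G_\alpha}(G_\alpha)[-1].
\]
The first term is $F$ by (C1), and the last one vanishes by (C2). So $\Phi_\alpha$ is fully faithful.

\emph{Step 2: semi-orthogonality.} The quasi-coherent derived category of $V_\alpha$ is generated by perfect complexes, and the direct image from $S_\alpha$ to $V_\alpha$ is conservative. Hence the restrictions of objects of $\DP(V_\alpha)$ generate $\DB(S_\alpha)$ as a thick subcategory \cite[Theorems 2.1.2 and 3.1.1]{BVdB}. So $\A_\alpha$ is generated by the objects
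\begin{equation}\label{generators}
p_\alpha^*P\ot\OO_{G_\alpha}(G_{1,\alpha}),\qquad P\in\DP(V_\alpha).
\end{equation}
Let $\alpha<\beta$. Since $\OO_{G_\alpha}^\vee=\OO_{G_\alpha}(G_\alpha)[-1]$, the morphisms from such a generator of $\A_\alpha$ to such a generator of $\A_\beta$ are computed by
\[
\mathbf{R}\Gamma\big(\Y,\;p_\alpha^*P^\vee\ot p_\beta^*P'\ot\OO_{G_\alpha}\ot\OO_{G_\beta}(G_{\alpha,\beta})\big)[-1].
\]
This vanishes by (C3) and the projection formula. So $\A=\langle\A_n,\dots,\A_1\rangle$ is admissible, and we have the stated decomposition with $\T={}^\perp\A$. The category $\A$ is $X$-linear, hence so is $\T$.

\emph{Step 3: $\T$ is admissible.} Put $\omega=\OO_\Y(K_{\Y/X})=\pi^!\OO_X$. By linearity, an object $T$ lies in $\T$ if and only if $\pi_*(T^\vee\ot B)=0$ for all $B\in\A$. Grothendieck duality gives
\[
\RHom\big(\pi_*(T^\vee\ot B),\OO_X\big)\simeq\pi_*(B^\vee\ot\omega\ot T),
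\]
and $\RHom(-,\OO_X)$ is a duality on $\DB(X)$ because $X$ is Gorenstein. Therefore $\T={}^\perp\A=(\A\ot\omega^{-1})^\perp$. The first description provides a right adjoint to the inclusion of $\T$, and the second a left adjoint.

\emph{Step 4: crepancy.} By (C2) and the projection formula, $\pi_*$ kills the generators \eqref{generators}. Hence $\pi^*\DP(X)\subset\T$. The sheaf $\omega/\OO_\Y$ has a filtration with quotients $\OO_{G_\alpha}(G_{1,\alpha})\in\A_\alpha$. So for $F\in\DP(X)$ the cone of $\pi^*F\to\pi^*F\ot\omega$ lies in $\A$. For $T\in\T$ we obtain
\[
\Hom(T,\pi^*F)\simeq\Hom(T,\pi^*F\ot\omega)\simeq\Hom(\pi_*T,F).\qedhere
\]
\end{proof}

Theorems \ref{main} and \ref{introdiv} now follow from the next two propositions, whose proofs are given in Section \ref{chains}.

\begin{prop}\label{keyroot}
In the situation of Theorem \ref{main}, let $Z_1,\dots,Z_N$ be the centres, in any order, and put $\E_Z=(\rho^*E_Z)_{\rm red}$. The sequence $\E_{Z_1},\dots,\E_{Z_N}$, repeated $m-1$ times, is a Lefschetz chain on $\Y$. To a term $\E_Z$ one attaches the morphism $g_Z\rho:\Y\to V_Z$ and the subvariety $\tilde Z$.
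\end{prop}

\begin{prop}\label{keydiv}
A divisorial resolution of a variety with Gorenstein rational singularities carries a Lefschetz chain.
\end{prop}

\subsection{Two vanishing results}

We use the Kawamata--Viehweg theorem in the following form \cite[Theorem 1-2-5 and Remark 1-2-6]{KMM}. Let $\phi:M\to S$ be a projective birational morphism, $(M,\Delta)$ a klt pair, and $L$ a $\QQ$-Cartier integral Weil divisor on $M$. If $L-K_M-\Delta$ is $\phi$-nef, then $\R^k\phi_*\OO_M(L)=0$ for $k>0$.

The conclusion also holds if $M$ is $\QQ$-factorial and klt, $(M,\Delta)$ is log canonical, and $L-K_M-\Delta$ is $\phi$-ample. To see this, replace $\Delta$ by $(1-\delta)\Delta$ with $\delta>0$ small.

We also need an elementary fact. Suppose that $S$ is normal, $D$ is a $\QQ$-Cartier integral Weil divisor on $S$, and $F$ is an exceptional prime divisor. Then
\begin{equation}\label{sections}
L=\phi^*D+cF\ \text{ with }c>-1\quad\Longrightarrow\quad\R^0\phi_*\OO_M(L)=\OO_S(D).
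\end{equation}
Indeed, if $\mathrm{div}(h)+D\ge0$, then the integral divisor $\mathrm{div}(h)+L$ is at least $cF$, hence effective. The other inclusion is clear.

The next theorem is the main ingredient of the paper. Its proof follows a divisorial sheaf through the steps of a minimal model program. That method is used in \cite{HW,BK} to prove vanishing theorems for threefolds in positive characteristic.

\begin{theo}\label{vanishing}
Let $X$ be a klt variety, $\nu:Y\to X$ a log resolution, and $A=K_Y+E-\nu^*K_X$. Let $0<t<1$ be rational, and let $L',L$ be integral divisors with
\[
tA-E\le L'\le L\le tA .
\]
\begin{enumerate}
\item We have $\nu_*\OO_Y(L)=\OO_X$.
\item Suppose that $\nu$ factors as $Y\xrightarrow{g}V\to X$, where $V\to X$ is a projective birational morphism of varieties and an isomorphism over an open set $U\subset X$. If every component of $L-L'$ meets $\nu^{-1}(U)$, then $g_*\OO_Y(L')\to g_*\OO_Y(L)$ is an isomorphism.
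\end{enumerate}
\end{theo}

No assumption is made on the singularities of $V$.

\begin{proof}
For (1) we take $V=U=X$. We may assume that $X$ is affine and that $V$ is normal.

All the coefficients of $A$ along $E$ are positive. So $(Y,E-\varepsilon A)$ is a klt pair for a small rational $\varepsilon>0$, and over $X$ we have
\[
K_Y+E\equiv A,\qquad K_Y+E-\varepsilon A\equiv(1-\varepsilon)A .
\]
Since $g$ is birational, a minimal model program with scaling for this pair over $V$ terminates \cite[Corollary 1.4.2]{BCHM}. We obtain a sequence of divisorial contractions and flips
\[
Y=Y^0\dashrightarrow Y^1\dashrightarrow\cdots\dashrightarrow Y^r,
\]
with morphisms $g^i:Y^i\to V$. A superscript $i$ on a divisor denotes its direct image on $Y^i$. Each $Y^i$ is $\QQ$-factorial and klt, and $A^r$ is nef over $V$. The steps are also $(K_Y+E)$-negative, so each pair $(Y^i,E^i)$ is log canonical \cite[Lemma 3.38]{KM}.

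We show that the complex $g^i_*\OO(L^i)$ is the same for all $i$. Write $L=tA-\Theta$ and $\Delta=E-\Theta$, so that $0\le\Theta,\Delta\le E$. Over $V$ we have
\begin{equation}\label{numerical}
L^i-(K_{Y^i}+\Delta^i)\equiv-(1-t)A^i .
\end{equation}
Let $\phi:Y^i\to S$ be the contraction used at step $i$. The divisor $-A^i$ is $\phi$-ample and $t<1$. Hence $\R^k\phi_*\OO(L^i)=0$ for $k>0$.

\emph{Divisorial contractions.} Here $S=Y^{i+1}$. Let $F$ be the exceptional divisor. We have $A^i=\phi^*A^{i+1}+bF$ with $b>0$. We also have $\Theta^i=\phi^*\Theta^{i+1}+\theta F$ with $\theta\le1$, because $\Theta^{i+1}$ is effective and the coefficients of $\Theta^i$ are at most $1$. So
\[
L^i=\phi^*L^{i+1}+(tb-\theta)F,\qquad tb-\theta>-1 .
\]
By \eqref{sections}, we get $\phi_*\OO(L^i)=\OO(L^{i+1})$.

\emph{Flips.} Let $\phi^+:Y^{i+1}\to S$ be the flipped contraction. Both contractions are small, so $\R^0\phi_*\OO(L^i)=\R^0\phi^+_*\OO(L^{i+1})$. It remains to prove that the higher direct images by $\phi^+$ vanish, and for this we may take $S$ affine.

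Let $H=\frac1kH'$, where $k$ is large and divisible and $H'$ is a general member of the very ample system $|-kA^i|$. By Bertini's theorem, $(Y^i,E^i+H)$ is log canonical. The divisor $K_{Y^i}+E^i+H$ is $\QQ$-linearly equivalent to the pull-back of $K_X$. So, if $H^+$ is the strict transform of $H$, the pair $(Y^{i+1},E^{i+1}+H^+)$ has the same discrepancies. In particular $(Y^{i+1},\Delta^{i+1}+H^+)$ is log canonical. Since $H^+\sim_\QQ-A^{i+1}$, formula \eqref{numerical} gives
\[
L^{i+1}-(K_{Y^{i+1}}+\Delta^{i+1}+H^+)\equiv tA^{i+1}.
\]
This class is $\phi^+$-ample because $t>0$. Hence $\R^k\phi^+_*\OO(L^{i+1})=0$ for $k>0$.

\emph{End of the proof.} We have shown that $g_*\OO(L)\simeq g^r_*\OO(L^r)$, and the same holds for $L'$. At each step we identified subsheaves of the function field, so these isomorphisms are compatible with the inclusion $\OO(L')\subset\OO(L)$.

Over $U$, the divisor $A^r$ is effective, exceptional and nef over $X$. It is therefore zero there, by the negativity lemma \cite[Lemma 3.39]{KM}. So every component of $E$ meeting $\nu^{-1}(U)$ has been contracted. In case (2), the divisors $L$ and $L'$ thus have the same image on $Y^r$, which proves the claim. In case (1) we have $L^r=0$, and both $Y^r$ and $X$ have rational singularities.
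\end{proof}

For divisorial resolutions, the following simpler statement is enough.

\begin{lem}\label{window}
Let $f:X'\to X''$ be a projective birational morphism of varieties with canonical singularities, with a single exceptional prime divisor $F$. Assume that $-F$ is $\QQ$-Cartier and $f$-nef, and write $K_{X'}=f^*K_{X''}+bF$. Let $D$ and $D'=f^*D+cF$ be $\QQ$-Cartier integral Weil divisors on $X''$ and $X'$. If $-1<c<b+1$, then $f_*\OO(D')=\OO(D)$. Moreover $f_*\OO(-F)=I_{f(F)}$.
\end{lem}

\begin{proof}
In degree $0$ the first assertion is \eqref{sections}, and the second one is clear. If $c\le b$, then $D'-K_{X'}\equiv(c-b)F$ is $f$-nef, so the higher direct images vanish. This also applies to $-F$.

Suppose that $b<c<b+1$. Then
\[
K_{X'}-D'=f^*(K_{X''}-D)+(b-c)F,\qquad-1<b-c<0\le b .
\]
By the case already treated, $f_*\OO(K_{X'}-D')=\OO(K_{X''}-D)$. On a klt variety the sheaf of a $\QQ$-Cartier Weil divisor is Cohen--Macaulay \cite[Corollary 5.25]{KM}. Grothendieck duality therefore gives
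\begin{align*}
f_*\OO(D')&=f_*\RHom(\OO(K_{X'}-D'),\omega_{X'})\\
&\simeq\RHom(\OO(K_{X''}-D),\omega_{X''}),
\end{align*}
and the last complex is concentrated in degree $0$.
\end{proof}

\subsection{Construction of the chains}\label{chains}

\begin{proof}[Proof of Proposition \ref{keyroot}]
Let $G_1,\dots,G_{(m-1)N}$ be the sequence. Its sum is $K_{\Y/X}$ by \eqref{canonical}. By \eqref{floor} we have $\rho_*\OO_{\E_Z}=\OO_{E_Z}$, so (C1) is Proposition \ref{acyclic}. The other two conditions come from the following claim.

\medskip
\noindent\textbf{Claim.} \emph{Let $\alpha\le\beta$, let $\gamma\in\{\alpha,\beta\}$, and write $G_\gamma=\E_Z$. Let $Y\xrightarrow{g}V\to X$ be a factorization of $\nu$, where $V\to X$ is projective, birational, and an isomorphism over a neighbourhood of the generic point of $Z$. Then $(g\rho)_*\OO_{G_\gamma}(G_{\alpha,\beta})=0$.}
\medskip

Put $D=G_{\alpha,\beta}$ and $D'=D-G_\gamma$. They are sums of $\lambda$ and $\lambda-1$ consecutive terms of the sequence, where $\lambda=\beta-\alpha+1$. Let $l=\lceil\lambda/N\rceil$, so that $1\le l\le m-1$. Both $\lambda$ and $\lambda-1$ lie between $(l-1)N$ and $lN$. As the sequence has period $N$, each $\E_j$ has coefficient $l-1$ or $l$ in $D$ and in $D'$.

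Put $t=l/m$, so that $ta_j=l/r_j$. We have
\[
ta_j-1\le\left\lfloor\frac{l-1}{r_j}\right\rfloor\le\left\lfloor\frac{l}{r_j}\right\rfloor\le ta_j .
\]
By \eqref{floor}, it follows that $\rho_*\OO(D')=\OO(L')$ and $\rho_*\OO(D)=\OO(L)$ with $tA-E\le L'\le L\le tA$. The divisor $L-L'$ is supported on $E_Z$, all of whose components map onto $Z$. By Theorem \ref{vanishing}(2), the map $(g\rho)_*\OO(D')\to(g\rho)_*\OO(D)$ is an isomorphism. This proves the Claim.

Condition (C2) is the Claim with $\gamma=\beta$ and $V=V_Z$.

For (C3), let $\alpha<\beta$, and write $G_\alpha=\E_Z$ and $G_\beta=\E_{Z'}$. Let $V$ be the image of $Y$ in $V_Z\times V_{Z'}$. The morphism $V\to X$ is projective, and it is an isomorphism outside $Z_{\rm sing}\cup Z'_{\rm sing}$. So it is an isomorphism near the generic point of $Z$ if $\dim Z\ge\dim Z'$, and near the generic point of $Z'$ otherwise. The complex $\OO_{G_\alpha}\ot\OO_{G_\beta}(G_{\alpha,\beta})$ is the cone of each of the two maps
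\[
\OO_{G_\alpha}(G_{\alpha,\beta-1})\to\OO_{G_\alpha}(G_{\alpha,\beta}),\qquad
\OO_{G_\beta}(G_{\alpha+1,\beta})\to\OO_{G_\beta}(G_{\alpha,\beta}).
\]
If $\dim Z\ge\dim Z'$, the Claim shows that both terms of the first map have zero direct image on $V$. Otherwise it shows the same for the second map. This proves (C3).
\end{proof}

For divisorial resolutions we pull back Weil divisors and round them down, one step at a time. Kawamata \cite{Kaw} uses such roundings to compare derived categories of toroidal orbifolds.

\begin{proof}[Proof of Proposition \ref{keydiv}]
Write $K_{X_i}=f_i^*K_{X_{i-1}}+b_iF_i$, with $b_i\ge0$. As $K_X$ is Cartier, $K_{X_i/X}$ is an integral divisor. We define inductively $\QQ$-Cartier integral Weil divisors
\[
0=D^i_0\le D^i_1\le\dots\le D^i_{n_i}=K_{X_i/X}
\]
on $X_i$, starting with $n_0=0$. For $\alpha\le n_{i-1}$, put $D^i_\alpha=\lfloor f_i^*D^{i-1}_\alpha\rfloor$. Then $K_{X_i/X}-D^i_{n_{i-1}}$ is a non-negative integral multiple of $F_i$. We complete the sequence by adding $F_i$ repeatedly until $K_{X_i/X}$ is reached.

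Fix $i$, and put $\bar\alpha=\min(\alpha,n_{i-1})$. We can write $D^i_\alpha=f_i^*D^{i-1}_{\bar\alpha}+c_\alpha F_i$. Here $-1<c_\alpha\le0$ for $\alpha\le n_{i-1}$, and $c_\alpha$ increases to $b_i$ as $\alpha$ runs from $n_{i-1}$ to $n_i$. So $-1<c_\beta-c_\alpha<b_i+1$ whenever $\alpha\le\beta$ or $\alpha,\beta\le n_{i-1}$. In both cases Lemma \ref{window} gives
\begin{equation}\label{descent}
f_{i*}\OO(D^i_\beta-D^i_\alpha)=\OO(D^{i-1}_{\bar\beta}-D^{i-1}_{\bar\alpha}).
\end{equation}
Applying this at the steps $s,s-1,\dots,i+1$, we see that for all $\alpha,\beta\le n_i$ the direct image of $\OO(D^s_\beta-D^s_\alpha)$ on $X_i$ is $\OO(D^i_\beta-D^i_\alpha)$.

Put $G_\beta=D^s_\beta-D^s_{\beta-1}$. These are effective Cartier divisors on $X_s$, with sum $K_{X_s/X}$. For $n_{i-1}<\beta\le n_i$, let $p_\beta$ be the morphism $X_s\to X_{i-1}$, and let $S_\beta=f_i(F_i)$. We check the three conditions for such a $\beta$.

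The direct image of $\OO(-G_\beta)$ on $X_i$ is $\OO(-F_i)$. So $p_{\beta*}\OO(-G_\beta)=I_{S_\beta}$ by Lemma \ref{window}. It follows that $p_\beta$ maps the scheme $G_\beta$ into $S_\beta$, and that $p_{\beta*}\OO_{G_\beta}=\OO_{S_\beta}$. This is (C1).

For $\alpha\le\beta$, the sheaf $\OO_{G_\beta}(G_{\alpha,\beta})$ is the cokernel of the inclusion
\[
\OO(D^s_{\beta-1}-D^s_{\alpha-1})\subset\OO(D^s_\beta-D^s_{\alpha-1}).
\]
Since $\overline{\beta-1}=\bar\beta=n_{i-1}$, formula \eqref{descent} shows that $p_{\beta*}$ turns this inclusion into an equality. This is (C2).

For $\alpha<\beta$, the complex in (C3) is the cone of a map $\OO_{G_\beta}(G_{\alpha+1,\beta})\to\OO_{G_\beta}(G_{\alpha,\beta})$, so $p_{\beta*}$ kills it by (C2). As $(p_\alpha,p_\beta)$ factors through $p_\beta$, we get (C3).
\end{proof}

\section{Conclusion: removing the stack structure}

\subsection{Passing to a smooth variety}

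The derived category of a smooth proper Deligne--Mumford stack with projective coarse space embeds in that of a smooth projective variety \cite{BLS}. We need a relative version for root stacks. The degeneration of projective space used below is the one that occurs for Brauer--Severi schemes of hereditary orders (see \cite{Art}).

\begin{prop}\label{variety}
Let $\rho:\Y\to Y$ be as in Section \ref{roots}. There are a smooth variety $W$, a projective morphism $\tau:W\to Y$ which is a trivial bundle with fibre $\prod_j\PP^{r_j-1}$ over $Y\setminus E$, and a $Y$-linear admissible embedding $\Psi:\DB(\Y)\to\DB(W)$ with $\Psi\rho^*\simeq\tau^*$.
\end{prop}

\begin{proof}
Suppose first that $E$ has one component, with a root of order $r$. Choose a flag of linear subspaces $P_1\subset\dots\subset P_{r-1}\subset\PP^{r-1}$ with $\dim P_k=k-1$. Let $W$ be obtained from $Y\times\PP^{r-1}$ by blowing up in turn the strict transforms of $E\times P_1,\dots,E\times P_{r-1}$. Let $B_1,\dots,B_{r-1}$ be the exceptional prime divisors, and $B_r$ the strict transform of $E\times\PP^{r-1}$.

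Locally on $Y$, this is a smooth base change of the toric case $(Y,E)=(\mathbb A^1,0)$. There $B_k$ corresponds to the ray of $e_0+e_k+\dots+e_{r-1}$, where $e_0$ is the ray of $\mathbb A^1$, and these $r$ rays span a cone of the fan. So $\tau^*E=\sum B_k$, and every intersection of some of the $B_k$ is a non-empty smooth projective toric variety.

Write $B_I=\sum_{k\in I}B_k$. For $I\ne\emptyset$, the Mayer--Vietoris resolution gives $\tau_*\OO_{B_I}=\OO_E$, hence $\tau_*\OO(-B_I)=\OO_Y(-E)$. Passing to the complement of $I$, we get $\tau_*\OO(B_I)=\OO_Y$ for $I\ne\{1,\dots,r\}$. Put $M_k=\OO_W(B_1+\dots+B_k)$ for $0\le k<r$. Comparing with \eqref{floor}, we find
\[
\tau_*(M_k^\vee\ot M_l)=\rho_*\OO_\Y((l-k)\E)=
\begin{cases}\OO_Y&\text{if }k\le l,\\ \OO_Y(-E)&\text{if }k>l.\end{cases}
\]
These are equalities of subsheaves of the function field, so they respect composition. Thus $\mathcal M=\bigoplus M_k$ and $\mathcal G=\bigoplus_{0\le k<r}\OO_\Y(k\E)$ define the same sheaf of algebras
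\[
\Lambda=\tau_*\mathcal{E}nd(\mathcal M)=\rho_*\mathcal{E}nd(\mathcal G).
\]

In general, let $W$ be the fibre product over $Y$ of the varieties attached to the $E_j$, and let $\mathcal M$ and $\mathcal G$ be the tensor products of the corresponding bundles. As $E$ has simple normal crossings, $W$ is locally a smooth base change of a product of toric models. So $W$ is smooth, and the last equality still holds by the K\"unneth formula.

Every character of every stabilizer of $\Y$ occurs in $\mathcal G$. Hence $\rho_*\mathcal{H}om(\mathcal G,-)$ identifies coherent sheaves on $\Y$ with coherent $\Lambda$-modules. Since $\Y$ is smooth, these modules have finite projective resolutions locally on $Y$.

Define $\Psi=-\ot_\Lambda\mathcal M$. Its right adjoint is $\Psi^!=\tau_*\mathcal{H}om(\mathcal M,-)$. The unit of the adjunction is an isomorphism on $\Lambda$, hence on every object, since this can be checked locally on $Y$. A left adjoint is $\mathsf S_\Y^{-1}\Psi^!\,\mathsf S_W$, where $\mathsf S_\Y$ and $\mathsf S_W$ are the relative Serre functors over $Y$. Finally, $\Psi$ is $Y$-linear and sends the summand $\OO_\Y$ of $\mathcal G$ to the summand $\OO_W$ of $\mathcal M$. So $\Psi\rho^*\simeq\tau^*$.
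\end{proof}

\begin{proof}[Proof of Corollary \ref{stable}]
Take $\T$ as in Theorem \ref{main}. Then $\Psi(\T)$ is admissible and $X$-linear, and $\Psi\pi^*\simeq(\nu\tau)^*$. As $\Psi$ is fully faithful, adjunction gives $\tau_*\Psi\simeq\rho_*$. So the isomorphisms of Definition \ref{def} carry over from $\T$ to $\Psi(\T)$.
\end{proof}

\subsection{Ordinary resolutions in higher dimension}

Our results leave the following question open. It is the original form of the hope expressed in \cite{Abu12}.

\begin{quest}
Let $X$ be a variety of dimension at least $4$ with Gorenstein rational singularities. Does $X$ have a categorical weakly crepant resolution inside an ordinary resolution of singularities?
\end{quest}

The answer is positive if $X$ has a divisorial resolution. It is also positive if $X$ has a prepared resolution whose discrepancies are all equal, since one may then take $\Y=Y$ in Theorem \ref{main}. Abuaf's conjecture on orbit closures in prehomogeneous vector spaces \cite[Conjecture 4.2.1]{Abu12} is a special case of the question. Theorem \ref{intromain} and Corollary \ref{stable} settle that conjecture only for the wider classes of ambient spaces allowed there.

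One cannot simply round our chain down from $\Y$ to $Y$. For example, blow up a point of a smooth surface, and then a point of the exceptional curve. Here $A=2E_1+3E_2$, and the non-zero increments of $\lfloor tA\rfloor$ for $0\le t<1$ are $E_2,E_1,E_2$. Since $\OO_{E_1}(E_1)=\OO_{\PP^1}(-2)$ has cohomology, condition (C2) fails.

Finally, we make no claim of minimality. The category $\T$ depends on the resolution and on $m$, and Hu and Schimpf \cite{HS} have shown that a variety with Gorenstein rational singularities need not have a minimal categorical resolution at all.

\end{document}
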